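\documentclass[10pt,oneside]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\step}[1]{\begin{flushleft}\underline{\bf #1}\end{flushleft}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Self-similar solutions to the Landau-Coulomb equation]{Self-similar solutions to the Landau-Coulomb equation below $L^{3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct forward self-similar solutions of the homogeneous Landau-Coulomb equation in $\R^3$ without any assumption of smallness, symmetry or regularity on the data. For $2<\alpha<3$, every nonnegative measure which is homogeneous of degree $-\alpha$ and is not supported on a line is the initial trace of a smooth positive solution $t^{-1}F(t^{-1/\alpha}v)$. The corresponding statement holds for discretely self-similar data. All these data have infinite mass, and none of them is locally in $L^{3/2}$. For bounded angular profiles we also determine the pointwise size of the solution.

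The construction combines a fixed point argument for a renormalized flow of finite mass with an interior estimate for the Fisher information, in which the equation is only required to hold in a ball.
\end{abstract}

\maketitle
\tableofcontents

This paper concerns the space homogeneous Landau equation with Coulomb potential,
\begin{equation}\label{eq:landau}
\partial_t f=Q(f):=\nabla\cdot\big(A[f]\nabla f-f\nabla a[f]\big)=A[f]:\nabla^2f+f^2,\qquad v\in\R^3,
\end{equation}
where
\[
A[f]=K*f,\qquad K(z)=\frac1{8\pi|z|}\Big(Id-\frac{z\otimes z}{|z|^2}\Big),\qquad a[f]=\frac1{4\pi|v|}*f .
\]
Guillen and Silvestre \cite{GS} proved that the Fisher information $\int|\nabla f|^2/f$ decreases along \eqref{eq:landau}, so that well localized solutions do not blow up. Golding, Gualdani and Loher \cite{GGL} then built global smooth solutions from data in weighted $L^{3/2}$, the borderline space for the boundedness of $A[f]$. They point to two regimes beyond their methods. One consists of data more singular than $L^{3/2}$. The other consists of solutions with only locally finite mass, which is where rescaling limits and self-similar solutions live.

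The two regimes meet in the scale invariant data. Fix an exponent $\alpha$ and put
\[
\cR_\lambda g(v)=\lambda^\alpha g(\lambda v),\qquad\text{or, for measures,}\qquad \cR_\lambda\mu(E)=\lambda^{\alpha-3}\mu(\lambda E).
\]
If $f$ solves \eqref{eq:landau}, then so does $t\mapsto\cR_\lambda f(\lambda^\alpha t)$. The data fixed by all the $\cR_\lambda$ have the form $\mu=|v|^{-\alpha}\sigma(v/|v|)$, with $\sigma$ a measure on the sphere. They are locally finite when $\alpha<3$, and their potential is not identically infinite when $\alpha>2$. Near the origin they belong to no $L^p$ with $p\ge3/\alpha$. As $\alpha$ runs through $(2,3)$, they are therefore the model singularities for the whole gap between $L^{3/2}$ and $L^1$. Making $\sigma$ small does not help, because $cf(ct,v)$ is a solution for every $c>0$.

We show that these data generate smooth solutions with the same invariance. The theorem is the counterpart for \eqref{eq:landau} of the result of Jia and \v Sver\'ak \cite{JS1} for the Navier-Stokes equations.

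\vspace{0.25cm}

{\bf Literature:} Villani \cite{Villani} constructed $H$-solutions for all data of finite mass, energy and entropy. After \cite{GS,GGL}, smooth solutions were obtained for finite entropy data with additional moments by Desvillettes, Golding, Gualdani and Loher \cite{DGGL} and by Ji \cite{Ji}. Xu \cite{Xu} recently bounded smooth solutions at positive times in terms of mass, energy and entropy alone. Uniqueness holds in $L^1_tL^\infty_v$ by Fournier \cite{Fournier}, and at the critical level by He, Ji and Luo \cite{HJL} and by Gualdani and Sun \cite{GSun}. All of these works concern solutions of finite mass. Local partial regularity is studied in \cite{GIV}.

Work on self-similarity for \eqref{eq:landau} has focused on blow-up: see \cite{BGS} for nonexistence results, \cite{Chen} for a perturbed equation, and the survey \cite{Silvestre_Review}. For Maxwell molecules, Bobylev and Cercignani \cite{BC} found self-similar solutions of the Boltzmann equation with infinite energy by Fourier methods, which are not available here. We have not found a construction of forward self-similar solutions of \eqref{eq:landau} in the literature.

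\vspace{0.25cm}

{\bf Main results:} Let $J$ be a time interval and $B$ a ball or $\R^3$. We call a measurable $f:J\times\R^3\to[0,\infty)$ a \emph{regular solution in $J\times B$} if:
\begin{itemize}
\item $\int f(t,v)(1+|v|)^{-1}\dd v$ is locally bounded in $t$;
\item on $J\times B$, the function $f$ is positive and is continuous together with all its $v$-derivatives;
\item \eqref{eq:landau} holds in $J\times B$ in the sense of distributions.
\end{itemize}
The values of $f$ outside $B$ enter only through the coefficients, and they may jump in time. A \emph{classical solution} is a regular solution in $(0,\infty)\times\R^3$ which is $C^1$ in time.

\begin{theorem}[Existence]\label{thm:main}
Let $2<\alpha<3$, and let $\mu$ be a nonnegative Radon measure on $\R^3$ which is not supported on a line.
\begin{enumerate}
\item[(i)] If $\cR_\lambda\mu=\mu$ for all $\lambda>0$, there is a positive $F\in C^\infty(\R^3)$ such that $f(t,v)=t^{-1}F(t^{-1/\alpha}v)$ is a classical solution of \eqref{eq:landau}. In particular,
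\[
A[F]:\nabla^2F+F^2+F+\frac1\alpha\,v\cdot\nabla F=0 .
\]
\item[(ii)] If $\cR_\Lambda\mu=\mu$ for one $\Lambda>1$, there is a classical solution with $f(t,v)=\Lambda^\alpha f(\Lambda^\alpha t,\Lambda v)$.
\end{enumerate}
In both cases $f$ has initial trace $\mu$: for every $\psi\in C^2_c(\R^3)$,
\begin{equation}\label{eq:trace}
\Big|\int\psi f(t)\dd v-\int\psi\dd\mu\Big|\le C(\psi,\mu,\alpha,\Lambda)\,t^{1/2},\qquad 0<t\le1 .
\end{equation}
\end{theorem}

In case (i) we set $\Lambda=2$ throughout. The measure $\mu$ may be singular. It can be carried by two non-parallel rays in case (i), and it can be purely atomic in case (ii). More regular data give more precise information.

\begin{theorem}[Pointwise behavior]\label{thm:pointwise}
Let $f$ be the solution constructed in Theorem \ref{thm:main}, and let $\mathcal A=\{1\le|v|\le\Lambda\}$.
\begin{enumerate}
\item[(i)] If $a[\mu]$ is bounded on $\mathcal A$, then $c/t\le\|f(t)\|_{L^\infty}\le C/t$ for all $t>0$, with $c>0$.
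\item[(ii)] If $\mu$ has a density which is bounded on $\mathcal A$, then $f(t,v)\le C(t+|v|^\alpha)^{-1}$.
\item[(iii)] If this density is continuous away from the origin, then $f(t)\to\mu$ locally uniformly in $\R^3\setminus\{0\}$ as $t\to0^+$.
\end{enumerate}
\end{theorem}

For a continuous angular profile $\sigma$, statement (iii) says that $|v|^\alpha F(v)-\sigma(v/|v|)\to0$ as $|v|\to\infty$. The solutions in (ii) are bounded in $L^p_{loc}$ for $p<3/\alpha$. They regularize at exactly the rate $1/t$ discussed in \cite{GGL}, and so they just miss Fournier's class $L^1_tL^\infty_v$.

\begin{remark}
For $g=|v|^{-\alpha}$, a direct computation gives
\[
A[g]\nabla g-g\nabla a[g]=\Big(\frac1{3-\alpha}-\frac{\alpha}{(5-\alpha)(\alpha-2)}\Big)\frac{v}{|v|^{2\alpha}},\qquad v\ne0 .
\]
This vanishes for $\alpha=5/2$, the Kolmogorov-type spectrum known in plasma physics \cite{KMN}. Thus $|v|^{-5/2}$ is stationary away from the origin. Theorem \ref{thm:main} shows that it is nevertheless the initial trace of a smooth solution which decays in time.
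\end{remark}

The mass, energy and entropy of our solutions are infinite, and for rough $\mu$ the global Fisher information is not available either. Their role is taken by the following local estimate.

\begin{theorem}[Interior estimate]\label{thm:interior}
Let $f$ be a regular solution in $(0,T)\times B_3$. Suppose that there are $M,\kappa>0$ such that, for all $t\in(0,T)$,
\begin{align}
&\int_{\R^3}\frac{f(t,v)}{1+|v|}\dd v\le M,\label{eq:A}\\
&\int_{|w|\ge3}K(v-w)f(t,w)\dd w\ge\kappa\,Id\qquad\text{for }v\in B_2.\label{eq:B}
\end{align}
Then
\[
\int_{B_{3/2}}\frac{|\nabla f(t)|^2}{f(t)}\dd v\le C(M,\kappa)\Big(1+\frac1t\Big),\qquad 0<t<T.
\]
\end{theorem}

The proof rests on the lifting and the spherical inequality of \cite{GS}, and it ends with a Riccati inequality as in \cite{Ji}. The closest earlier result is \cite[Theorem 1.2]{Xu}, a global bound with weight $\langle v\rangle^{-1}$ for solutions of finite energy and entropy. We borrow from \cite{Xu} the idea of comparing the weight with one that is constant on collision spheres, and of absorbing the error from nearby pairs. Our weight has compact support. To allow this, we let the range of the nearby pairs shrink like the square of the distance to the edge of the support.

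The general plan of Theorem \ref{thm:main}, a local estimate near the initial time followed by a fixed point argument, comes from \cite{JS1}. For rough and discretely self-similar Navier-Stokes data see \cite{Tsai,BT}. Finding profiles through an invariant convex set is a standard device in kinetic theory \cite{GPV,EMR}. It cannot be applied directly here, since there is no known semiflow on data of infinite mass. We use instead a finite mass flow, and feed the datum $\mu$ into it through a shell that expands with time.

\vspace{0.25cm}

{\bf Open Problems:} The main question below $L^{3/2}$ is the uniqueness of $H$-solutions, and this paper does not settle it. It provides the solutions on which the question can be tested.
\begin{itemize}
\item Is the profile $F$ determined by $\mu$? Is it stable in similarity variables? By analogy with \cite{JS2}, we expect that an unstable profile would lead to non-uniqueness of $H$-solutions.
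\item Does Theorem \ref{thm:main} hold for measures supported on a line? For such data \eqref{eq:B} fails at time zero.
\end{itemize}

\vspace{0.25cm}

{\bf Outline:} Section \ref{sec:known} lists the results we use. Theorem \ref{thm:interior} is proved in Section \ref{sec:interior}. Section \ref{sec:fixed} contains the fixed point argument, and Section \ref{sec:existence} the proof of Theorem \ref{thm:main}. Theorem \ref{thm:pointwise} is proved in Section \ref{sec:pointwise}. Two elementary lemmas are proved in the appendix.

\section{Known results and technical lemmas}\label{sec:known}

We begin with the finite mass theory.

\begin{theorem}[{\cite[Theorem 1.2 and Section 2]{GS}}]\label{thm:GS}
Let $g\ge0$ be nonzero, continuous and compactly supported. Then \eqref{eq:landau} has a unique global classical solution $\cS_tg$ with datum $g$. It is continuous up to $t=0$, and on bounded time intervals it lies below a Maxwellian. For $t>0$ it is positive and of Schwartz class. It conserves mass and energy, and it satisfies the entropy identity.
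\end{theorem}

If $g$ is smooth, linear parabolic theory shows that $\cS_tg$ is smooth up to $t=0$.

\begin{theorem}[{\cite[Theorem 1.1]{Xu}}]\label{thm:smoothing}
Suppose also that $g$ vanishes outside $B_3$, that $0<m_0\le\int g\le m_1$, and that $\int g\log_+g\le H$. Then $\|\cS_tg\|_{L^\infty}\le C(m_0,m_1,H,\tau)$ for $0<\tau\le t\le1$.
\end{theorem}

The statement in \cite{Xu} is for normalized mass and temperature. Under our assumptions both stay in a compact subset of $(0,\infty)$, so one reduces to that case by translation and scaling. For compactly supported data the bound also follows from \cite{Ji} and \cite{Silvestre}. Under the same assumptions, $A[\cS_tg]\ge c(1+|v|)^{-3}Id$ with $c=c(m_0,m_1,H)>0$; see \cite{Silvestre}.

\begin{theorem}[{\cite[Theorem 2]{Fournier}}]\label{thm:Fournier}
Two nonnegative weak solutions of \eqref{eq:landau} in $L^\infty(0,T;L^1((1+|v|^2)\dd v))\cap L^1(0,T;L^\infty)$ with the same initial datum coincide.
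\end{theorem}

We use two facts from linear parabolic theory.
\begin{enumerate}
\item[(L1)] Let $u\ge0$ solve $\partial_tu=\nabla\cdot(A\nabla u-bu)$ in a cylinder, with $A$ bounded and uniformly elliptic and $b\in L^\infty_tL^6_v$. On any smaller cylinder with the same top, the supremum and a H\"older norm of $u$ are at most $C\|u\|_{L^\infty_tL^1_v}$ \cite[Chapter III]{LSU}.
\item[(L2)] The interior Schauder estimates for $\partial_tu=A:\nabla^2u+g$ hold in $L^\infty_tC^{k+2,\beta}_v$ when $A$ is uniformly elliptic and $A,g\in L^\infty_tC^{k,\beta}_v$. No regularity in time is needed \cite{Brandt,Lieberman}.
\end{enumerate}

For a positive function $G$ on $S^2$, write $\Phi=\log G$ and $\Gamma_2=|\nabla_\sigma^2\Phi|^2+|\nabla_\sigma\Phi|^2$.

\begin{lemma}\label{lem:sphere}
If $G$ is smooth, positive and even on $S^2$, then
\begin{equation}\label{eq:Gamma2}
\int_{S^2}G|\nabla_\sigma\Phi|^2\le\frac4{19}\int_{S^2}G\,\Gamma_2,\qquad
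\int_{S^2}\frac{(\Delta_\sigma G)^2}{G}\le C\int_{S^2}G\,\Gamma_2 .
\end{equation}
\end{lemma}

The first inequality is the one in \cite[Section 9]{GS}. The second is proved in Appendix \ref{app}, as is the next lemma.

\begin{lemma}\label{lem:weak}
Let $\psi\in C^2_c(\R^3)$. If $f\ge0$ is smooth near the support of $\psi$ and $\int f/(1+|v|)<\infty$, then
\begin{equation}\label{eq:weak1}
\Big|\int\psi\,Q(f)\Big|\le C\|\nabla^2\psi\|_{L^\infty}\int_{{\rm supp}\,\psi}f\,a[f].
\end{equation}
If $f=\cS_tg$ with $t>0$, and $D(f)=-\int Q(f)\log f$, then also
\begin{equation}\label{eq:weak2}
\Big|\int\psi\,Q(f)\Big|\le C\|\nabla^2\psi\|_{L^\infty}D(f)^{1/2}\Big(\iint|v-w|f(v)f(w)\Big)^{1/2}.
\end{equation}
\end{lemma}

Finally, $\mathcal C$ denotes the set of $C^2$ functions supported in $\overline B_1$ with $\|\psi\|_{C^2}\le1$. We fix $\psi_0\in C_c^\infty(B_1)$ with $0\le\psi_0\le1$ and $\psi_0=1$ on $B_{1/2}$.

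\section{An interior estimate for the Fisher information}\label{sec:interior}

In this section we prove Theorem \ref{thm:interior}. The letter $C$ without further indication denotes an absolute constant. Note that $\int_{B_2}f\le3M$.

\step{Step 1: Weighted Functionals}

Let $d(v)=(1-|v|^2/4)_+$, which is $1$-Lipschitz, and let $\omega=d^{28}$. With $p=\nabla\log f$ and $H=\nabla^2\log f$, define
\[
I=\int\omega f|p|^2,\qquad Y=\int d^{14}f|p|^2,\qquad X=\int\omega f|p|^4,\qquad Z=\int\omega f|H|^2 .
\]
By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:IY}
I^2\le Y^2\le3MX .
\end{equation}
Integrating by parts in $X=\int\omega|p|^2p\cdot\nabla f$ gives $X\le C\int f(\omega|p|^2|H|+d^{27}|p|^3)$. Young's inequality then yields
\begin{equation}\label{eq:XZ}
X\le C(Z+M).
\end{equation}
The function $I$ is locally Lipschitz in time. Writing $Q(f)=\nabla\cdot(fU)$ with $U=A[f]p-\nabla a[f]$, we have for almost every $t$
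\begin{equation}\label{eq:dI}
I'=-\int f\,U\cdot\nabla\mathcal E,\qquad \mathcal E=-2\nabla\cdot(\omega p)-\omega|p|^2 .
\end{equation}

\step{Step 2: Splitting of the Kernel}

For a pair $(v,w)$ write $v=u+y$, $w=u-y$ and $y=r\sigma$ with $\sigma\in S^2$. Let $\eps\in(0,1/4]$, to be chosen later. Fix a smooth $\eta_0:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Set
\[
\delta(u)=\eps\,d(u)^2,\qquad \eta=\eta_0\big(r/\delta(u)\big),\qquad K_1=\eta^2K(v-w),\qquad K_2=(1-\eta^2)K(v-w),
\]
with $\eta=0$ where $d(u)=0$. The cutoff $\eta$ does not depend on $\sigma$.

Where $\eta\ne0$, we have $r\le d(u)/4$. Hence $d(v)$ and $d(w)$ lie between $\frac34d(u)$ and $\frac54d(u)$, and in particular $v,w\in B_2$. Conversely, $\eta=1$ if $v\in B_2$ and $|v-w|\le\eps d(v)^2/4$.

In $B_2$ we decompose $U=U_1+U_2$, where
\[
U_1(v)=\int K_1\big(p(v)-p(w)\big)f(w)\dd w,\qquad U_2=A_2p-b_2,
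\]
\[
A_2(v)=\int K_2f(w)\dd w,\qquad b_2(v)=-\int({\rm div}_wK_2)f(w)\dd w .
\]
Let $I'=T_1+T_2$ be the corresponding decomposition of \eqref{eq:dI}.

For $v\in B_2$ and $j\le2$ we have $|\nabla^j_{v,w}K_2|\le C|v-w|^{-1-j}$, and $K_2$ vanishes when $|v-w|\le\eps d(v)^2/4$. Moreover $K_2=K$ when $|w|\ge3$. So \eqref{eq:A} and \eqref{eq:B} give
\begin{equation}\label{eq:far}
A_2\ge\kappa\,Id,\qquad d^2|A_2|+d^4\big(|\nabla A_2|+|b_2|\big)+d^6|\nabla b_2|\le C_\eps M\qquad\text{in }B_2 .
\end{equation}

\step{Step 3: Separated Pairs}

We insert $\partial_j\mathcal E=-2\partial_k\partial_j(\omega p_k)-\partial_j(\omega|p|^2)$ into $T_2$ and integrate by parts in $v_k$. The boundary terms vanish because of the power of $d$ in $\omega$, and we find
\[
T_2=-2\sum_k\int f\,\partial_kU_2\cdot\nabla(\omega p_k)-\int f|p|^2\,U_2\cdot\nabla\omega .
\]
The leading term is $-2\sum_k\int\omega fA_2\partial_kp\cdot\partial_kp\le-2\kappa Z$. By \eqref{eq:far}, the sum of the other terms is at most
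\[
C_\eps M\int f\,d^{21}\big((1+|p|)|H|+1+|p|^3\big).
\]
We apply Young's inequality to the quantities $d^{14}|H|$ and $d^7|p|$, and then use \eqref{eq:XZ}. This gives
\begin{equation}\label{eq:T2}
T_2\le-\tfrac32\kappa Z+C(\eps,M,\kappa).
\end{equation}

\step{Step 4: Nearby Pairs}

Let $G=f(v)f(w)$ and $\Phi=\log G$. For fixed $(u,r)$ with $\eta\ne0$, these are smooth even functions of $\sigma$. Since $\nabla_v-\nabla_w=\nabla_y$, symmetrizing in $(v,w)$ and integrating by parts on each sphere gives
\[
2T_1=\iint\big(\mathcal E(v)+\mathcal E(w)\big)\frac{\eta^2}{16\pi r^3}\,\Delta_\sigma G\dd v\dd w .
\]
Put $e=-2\,{\rm tr}\,H-|p|^2$, so that $\mathcal E=\omega e-2\nabla\omega\cdot p$. Then $\mathcal E(v)+\mathcal E(w)=\omega(u)\mathcal E_0+\mathcal P$, where
\[
\mathcal E_0=e(v)+e(w)=-2\Delta_{v,w}\Phi-|\nabla_{v,w}\Phi|^2 .
\]
On the support of $\eta$, with $d=d(u)$, the remainder satisfies
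\begin{equation}\label{eq:P}
|\mathcal P|\le Cd^{27}\sum_{v'\in\{v,w\}}\Big(r\big(|H(v')|+|p(v')|^2\big)+|p(v')|\Big).
\end{equation}

We first treat $\omega(u)\mathcal E_0$, following \cite{GS}. Set
\[
\beta=d(u)^{14}\eta,\qquad s=\frac{\beta}{(16\pi r^3)^{1/2}},\qquad \mathcal D=\frac1{16\pi}\iint\frac{\beta^2}{r^5}\,G\,\Gamma_2\dd v\dd w .
\]
Let $\Omega_k=(e_k\times y)\cdot\nabla_y$, with $e_1,e_2,e_3$ the standard basis, and let $g_k=\Omega_k\Phi$. We have
\[
\Delta_\sigma=\sum_k\Omega_k^2,\qquad \sum_kg_k^2=|\nabla_\sigma\Phi|^2,\qquad \sum_k|\nabla_\sigma g_k|^2=\Gamma_2 .
\]
Each $\Omega_k$ generates isometries of $\R^6$, so $G\,\Omega_k\mathcal E_0=-2\nabla\cdot(G\nabla g_k)$, with $\nabla=\nabla_{v,w}$. Also $\Omega_ks=0$. Therefore
\begin{align*}
\iint s^2\mathcal E_0\,\Delta_\sigma G&=-\sum_k\iint s^2g_k\,G\,\Omega_k\mathcal E_0=-2\sum_k\iint G\,\nabla(s^2g_k)\cdot\nabla g_k\\
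&=-2\sum_k\iint G\big(|\nabla(sg_k)|^2-|\nabla s|^2g_k^2\big).
\end{align*}
There is no contribution from $r=0$. Indeed $\Phi$ is even in $y$, so $g_k=O(r^2)$ and $\nabla g_k=O(r)$.

For any function $\varphi$ we have $2|\nabla\varphi|^2=|\nabla_{u,r}\varphi|^2+r^{-2}|\nabla_\sigma\varphi|^2$. Moreover,
\[
|\nabla_{u,r}s|^2\le\frac1{16\pi r^3}\Big(\frac{3\beta^2}{r^2}+4|\nabla_{u,r}\beta|^2\Big).
\]
We keep only the angular part of $|\nabla(sg_k)|^2$, and apply the first inequality of \eqref{eq:Gamma2} on each sphere. Since $1-3\cdot\frac4{19}=\frac7{19}$,
\begin{equation}\label{eq:main}
\iint s^2\mathcal E_0\,\Delta_\sigma G\le-\frac7{19}\mathcal D+C\iint\frac{|\nabla_{u,r}\beta|^2}{r^3}\,G|\nabla_\sigma\Phi|^2 .
\end{equation}
The surplus $\frac7{19}\mathcal D$ pays for the remainder. By the Cauchy-Schwarz inequality and the second inequality of \eqref{eq:Gamma2},
\begin{equation}\label{eq:rem}
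\Big|\iint\mathcal P\,\frac{\eta^2}{16\pi r^3}\Delta_\sigma G\Big|\le\frac7{19}\mathcal D+C\iint\frac{\eta^2}{r\,\omega(u)}\,G\,\mathcal P^2 .
\end{equation}
Next, we note that
\[
|\nabla_\sigma\Phi|\le r\big(|p(v)|+|p(w)|\big),\qquad |\nabla_{u,r}\beta|^2\le Cd^{26}+Cd^{28}\delta^{-2}\mathbf 1_{\{r\ge\delta/2\}} .
\]
Adding \eqref{eq:main} and \eqref{eq:rem}, and using \eqref{eq:P} and the symmetry in $(v,w)$, we obtain
\[
T_1\le C\iint_{r<\delta(u)}f(v)f(w)\Big(d^{26}r\big(|H|^2+|p|^4\big)+d^{26}\frac{|p|^2}{r}+\eps^{-3}d^{22}|p|^2\Big)\dd v\dd w .
\]
Here $p$ and $H$ are evaluated at $v$, and $d$ may be evaluated at any of $u,v,w$.

Since $r<\eps d^2$, the first term is at most $C\eps M(Z+X)$. The third is at most $C\eps^{-3}MY$. In the second we use $d^{26}/r\le C\eps\,d(v)^{14}d(w)^{14}|v-w|^{-2}$, together with Hardy's inequality:
\[
\int\frac{d(w)^{14}f(w)}{|v-w|^2}\dd w\le4\int\big|\nabla(d^7\sqrt f)\big|^2\le C(Y+M).
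\]
Thus the second term is at most $C\eps Y(Y+M)$. With \eqref{eq:IY} and \eqref{eq:XZ}, we conclude that
\begin{equation}\label{eq:T1}
T_1\le C\eps MZ+C(\eps,M).
\end{equation}

\step{Step 5: Riccati Inequality}

Choose $\eps$ so that $C\eps M\le\kappa/2$ in \eqref{eq:T1}. Then \eqref{eq:T2}, \eqref{eq:T1}, \eqref{eq:XZ} and \eqref{eq:IY} give
\[
I'\le-\kappa Z+C(M,\kappa)\le-c(M,\kappa)I^2+C(M,\kappa).
\]
It follows that $I(t)\le C(M,\kappa)(1+1/t)$. Since $d\ge7/16$ on $B_{3/2}$, Theorem \ref{thm:interior} is proved. \qed

We record the consequences that will be needed.

\begin{corollary}\label{cor:local}
Under the assumptions of Theorem \ref{thm:interior} with $T\le1$, the following hold, with constants depending on $M$ and $\kappa$.
\begin{enumerate}
\item[(a)] $a[f](t,v)\le Ct^{-1/2}$ for $v\in B_{5/4}$.
\item[(b)] $|\int\psi\,(f(t)-f(s))|\le Ct^{1/2}$ for $\psi\in\mathcal C$ and $0<s<t<T$.
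\item[(c)] Let $\theta>0$ and $k\ge0$. On $[\theta,T)\times B_1$ we have $|\nabla^kf|+|\partial_t\nabla^kf|\le C_{\theta,k}$. In addition,
\[
f(t,0)\le C_\theta\sup_{t/2\le s\le t}\int_{B_1}f(s)\qquad\text{for }\theta\le t<T .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
By Hardy's inequality, $\int\omega(w)f(w)|v-w|^{-2}\dd w\le C(I+M)\le C/t$. The Cauchy-Schwarz inequality then bounds the contribution of $B_{3/2}$ to $a[f]$ by $Ct^{-1/2}$. For $v\in B_{5/4}$, the rest is at most $CM$. This is (a), and (b) follows from (a) and \eqref{eq:weak1}.

For (c), consider times $t\ge\theta/4$. The Sobolev inequality bounds $f(t)$ in $L^3(B_{3/2})$. Hence $\nabla a[f]$ is bounded in $L^6(B_{5/4})$, while $A[f]$ is bounded and uniformly elliptic in $B_{5/4}$. Now (L1) gives the last inequality, as well as a H\"older bound.

A bound for $f$ in $L^\infty_tC^{k,\beta}_v$ on a ball gives the same bound for $A[f]$ and $f^2$ on a smaller ball, because the distant part of $A[f]$ is smooth in $v$ by \eqref{eq:A}. We conclude by iterating (L2), and by using the equation for the time derivative.
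\end{proof}

\section{A fixed point of the renormalized flow}\label{sec:fixed}

Fix $\lambda>1$ and a nonzero function $\nu\ge0$, smooth away from the origin, with $\cR_\lambda\nu=\nu$. Let $\zeta\in C_c^\infty(B_2)$ be radial and nonincreasing, with $\zeta=1$ on $B_1$. Let $\chi\in C_c^\infty(B_3)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_2$. Set
\[
q=\zeta\nu-\cR_\lambda(\zeta\nu)=\big(\zeta(v)-\zeta(\lambda v)\big)\nu,\qquad m=\int\zeta\nu,\qquad\vartheta=\lambda^{\alpha-3}<1 .
\]
Then $q$ is smooth and nonnegative, it vanishes in $B_{1/\lambda}$, and $\int q=(1-\vartheta)m>0$. For $0<h\le1$ we consider the map
\[
\mathcal T_hg=\chi\,\cR_\lambda\cS_hg+q .
\]
It runs the equation for a time $h$, rescales, and supplies the outermost shell of the datum.

\begin{proposition}\label{prop:fixed}
For each $h\in(0,1]$, the map $\mathcal T_h$ has a fixed point $g_h\in C_c^\infty(B_3)$ with $g_h\ge q$ and $\int g_h\le m$. Moreover, for every $\psi\in C_c(\R^3)$,
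\begin{equation}\label{eq:hlimit}
\lim_{h\to0}\ \sup_{0\le s\le h}\Big|\int\psi\,(\cS_sg_h-\zeta\nu)\Big|=0 .
\end{equation}
\end{proposition}

\step{Step 1: An Invariant Convex Set}

Write $\mathcal H(g)=\int g\log_+g$. Let $\mathcal K$ be the set of continuous functions $g$ which vanish outside $B_3$ and satisfy
\[
q\le g\le N,\qquad \int g\le m,\qquad \mathcal H(g)\le H_* .
\]
This set is closed and convex in $C(\overline B_3)$. We choose $H_*$ and $N$ so that it contains $q$ and is invariant.

Let $g\in\mathcal K$. Clearly $\mathcal T_hg\ge q$ and $\int\mathcal T_hg\le\vartheta m+(1-\vartheta)m=m$. The negative part of the entropy is controlled by the mass and the energy, so $\mathcal H(\cS_hg)\le\mathcal H(g)+C(m)$. Next,
\[
\mathcal H(\chi\cR_\lambda\cS_hg)\le\vartheta\big(\mathcal H(\cS_hg)+\alpha m\log\lambda\big).
\]
We combine these with the inequality $(x+y)\log_+(x+y)\le x\log_+x+y\log_+y+(x+y)\log2$ to get
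\[
\mathcal H(\mathcal T_hg)\le\vartheta\,\mathcal H(g)+C(\lambda,\nu).
\]
Since $\vartheta<1$, the entropy constraint is preserved for a large $H_*$ which is independent of $h$ and $N$. Theorem \ref{thm:smoothing} now bounds $\|\mathcal T_hg\|_{L^\infty}$ by a constant which depends on $h$ but not on $N$. We take $N$ to be this constant.

\step{Step 2: Compactness and Continuity}

For $g\in\mathcal K$, the maximum principle applied to the last form of \eqref{eq:landau} gives $\cS_tg\le2N$ for $t\le1/(2N)$. Theorem \ref{thm:smoothing} covers the rest of $[0,h]$. So these solutions are uniformly bounded on $[0,h]\times\R^3$. Their coefficients are bounded and locally uniformly elliptic. By (L1) they are equicontinuous on compact subsets of $(0,h]\times\R^3$, and therefore $\mathcal T_h(\mathcal K)$ is precompact.

Suppose that $g_j\to g$ in $\mathcal K$. Any locally uniform limit of $\cS_tg_j$ is a bounded weak solution with bounded energy. By \eqref{eq:weak1} its initial datum is $g$, so it equals $\cS_tg$ by Theorem \ref{thm:Fournier}. Thus $\mathcal T_h$ is continuous, and Schauder's theorem provides a fixed point $g_h$. It is smooth because $\cS_hg_h$ and $q$ are smooth.

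\step{Step 3: The Limit $h\to0$}

The bound $H_*$ does not depend on $h$. The entropy identity therefore gives $\int_0^hD(\cS_sg_h)\dd s\le C$, uniformly in $h$. By \eqref{eq:weak2},
\[
\sup_{0\le s\le h}\Big|\int\psi\,(\cS_sg_h-g_h)\Big|\le C\|\nabla^2\psi\|_{L^\infty}h^{1/2},\qquad\psi\in C^2_c(\R^3).
\]
Hence every weak limit $g_0$ of the measures $g_h$ solves $g_0=\chi\cR_\lambda g_0+q$. The map $g\mapsto\chi\cR_\lambda g$ contracts the total variation norm by the factor $\vartheta$, so this equation has at most one solution among finite measures. The function $\zeta\nu$ is a solution. This proves \eqref{eq:hlimit} for $\psi\in C^2_c$, and the general case follows by density. \qed

\section{Construction of the self-similar solution}\label{sec:existence}

We now prove Theorem \ref{thm:main}. Constants in this section depend only on $\alpha$, $\Lambda$ and $\mu$. For a signed Radon measure $\gamma$ and $R>0$, put
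\[
[\gamma]_R=\sup_{\psi\in\mathcal C}\Big|\int\psi\dd(\cR_R\gamma)\Big|=R^{\alpha-3}\sup_{\psi\in\mathcal C}\Big|\int\psi(v/R)\dd\gamma\Big| .
\]

\step{Step 1: Ellipticity from Weak Closeness}

We claim that there are $\kappa,\eps_0\in(0,1]$ and an integer power $L\ge3$ of $\Lambda$ with the following property:
\begin{equation}\label{eq:ell}
g\ge0\ \text{ and }\ [g-\mu]_L\le\eps_0\quad\Longrightarrow\quad g\text{ satisfies \eqref{eq:B}}.
\end{equation}
The support of $\mu$ is invariant under dilation by $\Lambda^{\pm1}$ and is not contained in a line. It therefore contains two non-parallel vectors $w_1,w_2$ outside $\overline B_3$. The three points $w_1,\Lambda w_1,w_2$ of the support are not collinear. Choose $L$ large, and $\varphi\in C_c^\infty(B_L\setminus\overline B_3)$ with $0\le\varphi\le1$ and $\varphi=1$ near these points.

For a unit vector $\xi$, the quantity $K(v-w)\xi\cdot\xi$ vanishes only when $w$ lies on the line $v+\R\xi$. So the continuous function $\int\varphi(w)K(v-w)\xi\cdot\xi\dd\mu(w)$ has a positive minimum over $(v,\xi)\in\overline B_2\times S^2$. The integrands form a bounded family in $C^2_c(B_L)$, and \eqref{eq:ell} follows.

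\step{Step 2: Approximation}

Put $\lambda_n=2^{2^{-n}}$ in case (i) and $\lambda_n=\Lambda$ in case (ii). In both cases $\Lambda$ and $L$ are integer powers of $\lambda_n$.

Let $\mu_n$ be an average of the measures $\cR_sO_\#\mu$ against a smooth approximate identity in $(s,O)\in(0,\infty)\times SO(3)$. This group acts transitively on $\R^3\setminus\{0\}$, and $\mu(\{0\})=0$ by scaling. So $\mu_n$ has a density which is smooth away from the origin. We also have $\cR_{\lambda_n}\mu_n=\mu_n$, $[\mu_n-\mu]_1\to0$, and $\mu_n(B_2)\le M_0$ for some $M_0$ independent of $n$.

Apply Proposition \ref{prop:fixed} with $\lambda=\lambda_n$ and $\nu=\mu_n$. Set $t_k=\lambda^{k\alpha}h/(\lambda^\alpha-1)$ for $k\in\mathbb Z$, so that $t_1-t_0=h$. Define
\[
f_n(t)=\cR_\lambda^{-k}\,\cS_{\lambda^{-k\alpha}t-t_0}\,g_h\qquad\text{for }t_k\le t<t_{k+1}.
\]
Then $f_n(t)=\cR_\lambda f_n(\lambda^\alpha t)$ for all $t>0$, and $f_n$ solves \eqref{eq:landau} on each interval $(t_k,t_{k+1})$. At time $t_k$ it jumps from $\cR_\lambda^{-k}\cR_\lambda\cS_hg_h$ to $\cR_\lambda^{-k}g_h$. By the fixed point equation, these two functions agree in $B_{\lambda^{k-1}}$.

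Let $t_*=L^\alpha t_0$, which is one of the $t_k$. All jumps after $t_*$ take place outside $B_L$. Hence
\begin{equation}\label{eq:H1}
f_n\text{ is a regular solution in }(t_*,\infty)\times B_3,\text{ and it is right continuous at }t_* .
\end{equation}
For $k\le0$, the operator $\cR_\lambda^{-k}$ does not increase mass. Therefore
\begin{equation}\label{eq:H2}
\int f_n(t)\le M_0\qquad\text{for }0<t\le t_0 .
\end{equation}
Put $e_n(t)=[f_n(t)-\mu]_1$. The interval $[t_0,t_*]$ meets a number of periods which does not depend on $h$. For $k\ge0$ we have $\cR_\lambda^{-k}(\zeta\mu_n)=\mu_n$ in $B_1$. Also, $\mathcal C$ is precompact in the uniform norm. By \eqref{eq:hlimit}, we can thus choose $h=h_n$ so small that
\begin{equation}\label{eq:H3}
t_*\le\frac1n,\qquad \sup_{t_0\le t\le t_*}e_n(t)\le\delta_n:=[\mu_n-\mu]_1+\frac1n .
\end{equation}
The times $t_0$ and $t_*$ depend on $n$, and $\delta_n\to0$.

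\step{Step 3: Uniform Estimates}

We claim that there are $M,C_1$ and $T_0\in(0,1]$ such that, for all large $n$, the function $f_n$ satisfies \eqref{eq:A} and \eqref{eq:B} for $t_*\le t\le T_0$, and
\begin{align}
e_n(t)&\le\delta_n+C_1t^{1/2}&&\text{for }t_*\le t\le T_0,\label{eq:close}\\
\int_{B_R}f_n(t)&\le MR^{3-\alpha}&&\text{for }R\ge1,\ 0<t\le T_0.\label{eq:growth}
\end{align}
The point is that, by self-similarity, the hypotheses of Theorem \ref{thm:interior} at a given time only require information from strictly earlier times.

Suppose that $e_n\le\eps_0$ on $[t_0,T]$ for some $T\ge t_*$. Testing with $\psi_0$ for $s\ge t_0$, and using \eqref{eq:H2} for $s\le t_0$, we get $\int_{B_{1/2}}f_n(s)\le C$ for all $s\le T$. So, for $t\le\Lambda^\alpha T$ and every integer $k\ge1$,
\[
\int_{B_{\Lambda^k/2}}f_n(t)=\Lambda^{k(3-\alpha)}\int_{B_{1/2}}f_n(\Lambda^{-k\alpha}t)\le C\Lambda^{k(3-\alpha)} .
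\]
This gives the bound in \eqref{eq:growth} for $t\le\Lambda^\alpha T$. Since $\alpha>2$, summing over $k$ gives \eqref{eq:A} for the same times. The constant $M$ is independent of $n$ and $T$.

For $t_*\le t\le\Lambda^\alpha T$ we have $L^{-\alpha}t\in[t_0,T]$. Hence $[f_n(t)-\mu]_L=e_n(L^{-\alpha}t)\le\eps_0$, and \eqref{eq:B} holds by \eqref{eq:ell}.

By \eqref{eq:H1}, Corollary \ref{cor:local}(b) applies with $t_*$ as the initial time. Together with \eqref{eq:H3}, it yields
\[
e_n(t)\le\delta_n+C_1t^{1/2}\qquad\text{for }t_*\le t\le\min(\Lambda^\alpha T,1),
\]
with $C_1=C_1(M,\kappa)$. Set $T_0=\min\{1,(\eps_0/2C_1)^2\}$, and take $n$ so large that $\delta_n\le\eps_0/2$ and $t_*\le T_0$. We have shown that the bound $e_n\le\eps_0$ extends from $[t_0,T]$ to $[t_0,\min(\Lambda^\alpha T,T_0)]$. It holds for $T=t_*$ by \eqref{eq:H3}. After finitely many steps we reach $T=T_0$, and the claim follows.

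\step{Step 4: Passing to the Limit}

By Step 3 and Corollary \ref{cor:local}(c), the $v$-derivatives of $f_n$ of each order are bounded and equi-Lipschitz on compact subsets of $(0,T_0)\times B_1$, for large $n$. By self-similarity, the same is true in $(0,R^\alpha T_0)\times B_R$ for every $R=\Lambda^k$. These cylinders exhaust $(0,\infty)\times\R^3$. So a subsequence converges locally uniformly, with all $v$-derivatives, to a function $f\ge0$.

By \eqref{eq:growth} and its rescalings, $\int_{|w|>R}f_n(t,w)|w|^{-1}\dd w\le CR^{2-\alpha}$ whenever $t\le R^\alpha T_0$ and $R$ is a power of $\Lambda$. Hence $A[f_n]\to A[f]$ locally uniformly. It follows that $f$ is $C^1$ in time and solves \eqref{eq:landau}. It also satisfies \eqref{eq:A} and \eqref{eq:B} for $0<t\le T_0$.

From \eqref{eq:close} we get $[f(t)-\mu]_1\le C_1t^{1/2}$ for $t\le T_0$. Rescaling this by a large power of $\Lambda$ gives \eqref{eq:trace}. In particular, $f(t)\not\equiv0$ for small $t$. Since $\partial_tf\ge A[f]:\nabla^2f$ and $A[f]$ is locally uniformly elliptic, the strong maximum principle shows that $f>0$.

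In case (ii), $f$ inherits the invariance of $f_n$ under the factor $\Lambda$. In case (i), $f_n$ is invariant under $\lambda_j$ for all $j\le n$. So $f$ is invariant under a dense subgroup of dilations, and by continuity under all of them. Taking $F=f(1)$ completes the proof of Theorem \ref{thm:main}. \qed

\section{Pointwise behavior}\label{sec:pointwise}

We prove Theorem \ref{thm:pointwise} by applying Corollary \ref{cor:local} in small balls around a point $v_0\in\mathcal A$. All constants are uniform in $v_0$. For dyadic $\rho\le1$, consider the solution
\[
f_\rho(t,v)=\rho^2f(\rho^2t,v_0+\rho v).
\]
For $f_\rho$, the integral in \eqref{eq:A} at time $t/\rho^2$ equals
\[
P_\rho(t)=\int\frac{f(t,v)}{\rho+|v-v_0|}\dd v .
\]
We rescale the bounds \eqref{eq:A} and \eqref{eq:B} for $f$ by a fixed power $R\ge\Lambda+3$ of $\Lambda$. This gives $M_1,\kappa_1>0$ such that $P_1(t)\le M_1$ for $t\le T_0$, and such that every $f_\rho$ satisfies \eqref{eq:B} with constant $\kappa_1$ for $\rho^2t\le T_0$.

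\step{Step 1: Proof of (i)}

Let $M=3M_1+32\pi\sup_{\mathcal A}a[\mu]+1$. We claim that, for a small $\tau\in(0,T_0]$ and all dyadic $\rho\le1$,
\begin{equation}\label{eq:Prho}
P_\rho(t)\le M\qquad\text{for }0<t\le\tau\rho^2 .
\end{equation}
This holds for $\rho=1$. Assume it for $2\rho$, and let $t\le\tau\rho^2$. For all dyadic $\rho'\in[\rho,1]$, we then have $P_{\rho'}\le P_\rho\le2P_{2\rho}\le2M$ up to time $t$. Corollary \ref{cor:local}(b), applied to $f_{\rho'}$, gives
\[
\int\psi_0\Big(\frac{v-v_0}{\rho'}\Big)f(t)\dd v\le\mu\big(B_{\rho'}(v_0)\big)+C(M,\kappa_1)\,t^{1/2}.
\]
We now use the two elementary inequalities
\[
\frac1{\rho+|x|}\le\frac3{1+|x|}+4\sum_{\rho\le\rho'\le1}\frac{\psi_0(x/\rho')}{\rho'},\qquad \sum_{\rho'}\frac{\mathbf 1_{\{|x|<\rho'\}}}{\rho'}\le\frac2{|x|},
\]
in which the sums are dyadic. They yield
\[
P_\rho(t)\le3M_1+32\pi\,a[\mu](v_0)+C(M,\kappa_1)\,\tau^{1/2}.
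\]
This is at most $M$ if $\tau$ is small, and \eqref{eq:Prho} follows by induction.

Given $t\le\tau/2$, choose $\rho$ with $\tau\rho^2/8<t\le\tau\rho^2/2$. Parts (a) and (c) of Corollary \ref{cor:local}, applied to $f_\rho$, give $a[f](t,v_0)\le C$ and $f(t,v_0)\le C/t$. By self-similarity, there is $c>0$ such that
\begin{equation}\label{eq:outer}
f(t,v)\le\frac Ct,\qquad a[f](t,v)\le C|v|^{2-\alpha}\qquad\text{whenever }t\le c|v|^\alpha .
\end{equation}
The function $tf(t,v)$ is continuous, positive, and invariant under $(t,v)\mapsto(\Lambda^\alpha t,\Lambda v)$. The region $t\ge c|v|^\alpha$, $t>0$, is covered by the images of a compact set under the powers of this map. So $tf$ is bounded above and below by positive constants in that region. This proves (i).

\step{Step 2: Proof of (ii)}

The density of $\mu$ is at most $C|v|^{-\alpha}$, so $a[\mu]$ is bounded on $\mathcal A$ and Step 1 applies. Let $m_\rho(t)=\int_{B_\rho(v_0)}f(t)$ for dyadic $\rho\le1/2$. By \eqref{eq:outer}, $a[f]$ is bounded in $B_{1/2}(v_0)$ for small times. Testing with $\psi_0((v-v_0)/\rho)$ and using \eqref{eq:weak1}, we find
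\[
m_{\rho/2}(t)\le C\rho^3+C\rho^{-2}\int_0^tm_\rho(s)\dd s .
\]
For a small $\tau'\le\tau$, the numbers $N_\rho=\rho^{-3}\sup_{t\le\tau'\rho^2}m_\rho(t)$ therefore satisfy $N_{\rho/2}\le C+C\tau'N_\rho$. We fix $\tau'$ with $C\tau'\le1/2$. Since $N_{1/2}\le C$, all the $N_\rho$ are then bounded.

For small $t$, choose $\rho$ with $\tau'\rho^2/8<t\le\tau'\rho^2/2$. The last inequality of Corollary \ref{cor:local}(c), applied to $f_\rho$, gives $f(t,v_0)\le CN_\rho\le C$. By self-similarity, $f(t,v)\le C|v|^{-\alpha}$ when $t\le c'|v|^\alpha$, for some $c'>0$. Together with (i), this proves (ii).

\step{Step 3: Proof of (iii)}

Let $t_j\to0^+$ and $v_j\to\bar v\ne0$. It suffices to show that $f(t_j,v_j)\to\mu(\bar v)$. By (ii) we have $f\le C|v|^{-\alpha}$. Combined with \eqref{eq:trace}, this shows that $A[f](t,v)\to A[\mu](\bar v)$ as $(t,v)\to(0,\bar v)$. It also shows that $\nabla a[f]$ is bounded near $\bar v$. The matrix $\bar A=A[\mu](\bar v)$ is positive definite, because $\mu$ is not supported on a line.

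The functions $u_j(s,y)=f(t_js,v_j+t_j^{1/2}y)$ are uniformly bounded on balls whose radii tend to infinity. They solve
\[
\partial_su_j=\nabla^2:(A_ju_j)-2t_j^{1/2}\,\nabla\cdot(b_ju_j),
\]
where $A_j$ and $b_j$ are $A[f]$ and $\nabla a[f]$ evaluated at $(t_js,v_j+t_j^{1/2}y)$. Their initial traces converge locally uniformly to the constant $\mu(\bar v)$. By (L1), every subsequence has a further subsequence converging locally uniformly in $\{s>0\}$. The limit is a bounded weak solution of $\partial_su=\bar A:\nabla^2u$ with datum $\mu(\bar v)$, so it is constant. Evaluating at $(s,y)=(1,0)$ proves (iii). \qed

\appendix
\section{Proof of Lemmas \ref{lem:sphere} and \ref{lem:weak}}\label{app}

\step{Proof of the second inequality in \eqref{eq:Gamma2}}

An integration by parts on the sphere gives
\[
\int G|\nabla_\sigma\Phi|^4=-\int G\Big(|\nabla_\sigma\Phi|^2\Delta_\sigma\Phi+2\nabla_\sigma^2\Phi(\nabla_\sigma\Phi,\nabla_\sigma\Phi)\Big)\le4\int G|\nabla_\sigma\Phi|^2|\nabla^2_\sigma\Phi| .
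\]
Hence $\int G|\nabla_\sigma\Phi|^4\le16\int G|\nabla_\sigma^2\Phi|^2$. The claim follows, since $\Delta_\sigma G=G(\Delta_\sigma\Phi+|\nabla_\sigma\Phi|^2)$. \qed

\step{Proof of Lemma \ref{lem:weak}}

We have $\int\psi Q(f)=\int f\,(A[f]:\nabla^2\psi+2\nabla a[f]\cdot\nabla\psi)$, and $|A[f]|\le a[f]$. By symmetry,
\[
2\int f\,\nabla a[f]\cdot\nabla\psi=-\frac1{4\pi}\iint f(v)f(w)\,\frac{(v-w)\cdot(\nabla\psi(v)-\nabla\psi(w))}{|v-w|^3}\dd v\dd w .
\]
The fraction is at most $\|\nabla^2\psi\|_{L^\infty}|v-w|^{-1}$ in absolute value, and it vanishes unless $v$ or $w$ lies in the support of $\psi$. This gives \eqref{eq:weak1}.

For \eqref{eq:weak2} we argue as in \cite{Villani}. With $p=\nabla\log f$,
\[
\int\psi Q(f)=-\frac12\iint f(v)f(w)\,K(v-w)\big(p(v)-p(w)\big)\cdot\big(\nabla\psi(v)-\nabla\psi(w)\big)\dd v\dd w .
\]
The same formula with $\psi=\log f$ gives $-D(f)$. It remains to apply the Cauchy-Schwarz inequality. \qed

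\end{document}
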